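# Explicit exactly $k$-wise independent permutations, and a positive form of integral Schur–Weyl duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct sets of $n^{O(k)}$ permutations of $n$ points that act exactly uniformly on ordered $k$-tuples. Each permutation and its inverse can be evaluated from its index in time polynomial in $k\log n$. The construction works for every $n$ and every $k\le n^{1-\varepsilon}$, and the key length $O(k\log n)$ is optimal up to a constant factor. This solves, in that range, a problem of Kaplan, Naor and Reingold which was open already for $k=4$. For all $k\le n$ we give a deterministic construction in time $n^{O(k)}$. We deduce a version of integral Schur–Weyl duality for partition algebras with nonnegative coefficients.

## 1. Introduction

Throughout, $n\ge2$, $[n]=\{1,\dots,n\}$, and $(n)_k=n(n-1)\cdots(n-k+1)$. Let $P(g)$ be the permutation matrix of $g\in S_n$. Bowman, Doty and Martin [BDM] proved Schur–Weyl duality between $S_n$ and the partition algebra $\mathcal P_k(n)$ over every commutative ring; see also [Don]. Over $\mathbb Z$ their theorem says that

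$$\Lambda:=\operatorname{End}_{\mathcal P_k(n)}\big((\mathbb Z^n)^{\otimes k}\big)=\sum_{g\in S_n}\mathbb Z\,P(g)^{\otimes k}. \tag{1}$$

A sum $\sum_s P(g_s)^{\otimes k}$ records how the list $(g_s)$ moves $k$-tuples. So (1) determines which statistics of $k$-tuples are realised by *signed* lists of permutations. Realising them by actual lists is harder. Even the analogue of Birkhoff's theorem fails, by an example of Roberson and Schmidt [Dot].

The central case is that of uniform statistics. A *family* is a finite indexed list of permutations, with repetitions allowed. It is **$k$-wise uniform**, or exactly $k$-wise independent, if a uniformly random member sends any $k$ distinct points to any $k$ distinct points with probability exactly $1/(n)_k$. The size of such a family is a multiple of $(n)_k$, so it is at least $n^{k/2}$.

### Previous results

For $k\le3$, the cyclic, affine and projective groups give optimal examples for suitable $n$. For $k\ge4$ and $n\ge25$, no subgroup other than $A_n$ and $S_n$ is $k$-wise uniform. Kaplan, Naor and Reingold [KNR] posed the problem of constructing small $k$-wise uniform families. The best results I know of are these.

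* There are explicit *approximately* $k$-wise uniform families, with error $\delta$ and key length $O(k\log n+\log(1/\delta))$ [KNR, Kas].
* Alon and Lovett [AL] obtain exact *weighted* distributions with support of size $n^{O(k)}$. They also show that approximate distributions are close to exact ones.
* Kuperberg, Lovett and Peled [KLP] prove that exact sets of size $n^{O(k)}$ *exist*. They point out that their method gives no efficient algorithm, even a randomised one.
* Finucane, Peled and Yaari [FPY] construct exact sets of size at most $k^{2n}$ when $n$ and $k+1$ are powers of two.
* Harvey and Sahami [HS] construct families of size $n^{O(k)}$ with the weaker property that the *relative order* of any $k$ points is uniform.

To my knowledge, no explicit exact family of size polynomial in $n$ was known for any fixed $k\ge4$.

### New results

**Theorem A.** *For every $\varepsilon\in(0,1)$ there are a constant $C_\varepsilon$ and a deterministic algorithm with the following property. For all $n$ and $1\le k\le n^{1-\varepsilon}$ there is a $k$-wise uniform family $(\pi_s)_{s\in[N]}$ of $N\le n^{C_\varepsilon k}$ distinct permutations of $[n]$. The algorithm computes $N$ from $(n,k)$, and computes $\pi_s(x)$ and $\pi_s^{-1}(x)$ from $(n,k,s,x)$, in time polynomial in $k\log n$.*

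For example, this gives an efficient block cipher on $d$-bit strings, with keys of length $O(kd)$, that is perfectly indistinguishable from a random permutation under $k$ adaptive forward and inverse queries. The images of a fixed $b$-set give explicit $k$-$(n,b,\lambda)$ designs with $n^{O(k)}$ blocks, possibly repeated, for every $k\le b\le n$.

**Theorem B.** *There is an absolute constant $C$ with the following property. For all $1\le k\le n$ and every multiple $N\ge n^{Ck}$ of $(n)_k$, a $k$-wise uniform family of size exactly $N$ can be listed deterministically in time polynomial in $N$. If $k\le n^{1-\varepsilon}$ and $N\ge n^{C'_\varepsilon k}$, for a suitable constant $C'_\varepsilon$, the family can be chosen so that its members and their inverses are evaluated in time polynomial in $\log N$.*

Let $\mathcal K$ be the real cone generated by the matrices $P(g)^{\otimes k}$, and put $\mathbf J=\frac{(n)_k}{n!}\sum_gP(g)^{\otimes k}$. This matrix has integer entries, so $\mathbf J\in\Lambda\cap\mathcal K$.

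**Theorem C.** *There is an absolute constant $C$ such that, for all $1\le k\le n$, every $A\in\Lambda$ with $A-n^{Ck}\mathbf J\in\mathcal K$ is a sum of matrices $P(g)^{\otimes k}$.*

Some shift into the cone is necessary. For $k=2$, the matrix $\mathbf J$ is such a sum exactly when there is a projective plane of order $n$, and there is none of order $6$.

The constants are not optimised. For $k>n^{1-\varepsilon}$ I do not obtain fast evaluation and optimal key length together. In that range Theorem B gives optimal key length, while $S_n$ itself gives fast evaluation with key length $O(k^{1/(1-\varepsilon)}\log n)$.

### Method

Our family has two parts. The *reserve* is supported on a short list of permutations whose Kronecker powers span the centraliser algebra. The *bulk* is a nearly uniform family, slightly reweighted to cancel the bias of the reserve. The tiny error left by the bulk is then cancelled exactly by reweighting the reserve.

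We cannot afford to compute this error. However, exact reweighting needs only an unbiased estimator of it, provided that the estimator has a short seed and that *every value it takes* is tiny. A mixing bound does not by itself supply such an estimator. We construct one for a variant of the Thorp shuffle [Tho], by showing that the error is carried by collision patterns with short descriptions. This works modulo functions of $k/2$ coordinates, and those are removed by induction on $k$.

Combining signed solutions with large positive ones goes back to Graver–Jurkat [GJ] and Wilson [Wil]. Corrections of almost independent distributions appear in [AGM, AL]. We also use small-bias spaces [NN, AGHP] and the Fourier expansion of decision trees [KM].

## 2. Notation and estimators

Let $X$ be the set of $k$-tuples of distinct elements of $[n]$, and let $Q=|X|=(n)_k$. Let $\rho(g)$ be the $X\times X$ matrix with $\rho(g)(y,x)=\mathbf 1[gx=y]$, and put $\mathcal A=\rho(\mathbb QS_n)$. For a family $\mathcal F$, let $\rho(\mathcal F)$ be the average of $\rho$ over $\mathcal F$. Let $U$ be the matrix with all entries $1/Q$. Then $\mathcal F$ is $k$-wise uniform exactly when $\rho(\mathcal F)=U$.

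Statistics of $k$-tuples determine those of shorter tuples. This gives the following observation.

$(*)$ Let $n'\le n$. If an element of $\mathbb QS_{n'}$ acts on tuples of $\min(k,n')$ distinct points of $[n']$ as the uniform average over $S_{n'}$ does, then it also acts on $X$ as that average does.

*Efficient* means in deterministic time polynomial in $k\log n$. A number is *small* if it is at most $n^{O(k)}$. A *small set* has small size and an efficiently computable and invertible numbering. Examples are $X$, $S_{k+1}$ and $\{0,1\}^{O(k\log n)}$. A sum over an efficiently recognisable subset of a small set is treated as a sum over the whole set, with zero terms added.

A *program* for $g$ is a pair of Boolean circuits computing $g$ and $g^{-1}$. A family is *explicit* if it is indexed by a small set and a program for each member is efficiently computable from its index.

**Definition.** Let $\varphi$ be a rational-valued function on a small set, such as the entries of a matrix. An *estimator for $\varphi$ with bound $\beta$* consists of a small set $Z$, a small positive integer $D$, and an efficiently computable function $\tilde\varphi$ with values in $D^{-1}\mathbb Z$, such that

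$$\varphi(x)=\mathbb E_{z\in Z}\,\tilde\varphi(x,z),\qquad |\tilde\varphi(x,z)|\le\beta\quad\text{for all }x,z.$$

The numbers $|Z|$ and $D$ must be efficiently computable.

In an *$\mathcal F$-estimator*, $\tilde\varphi$ also receives a program for a member $f$ of the family $\mathcal F$, and the expectation is over both $f$ and $z$. The running time may be polynomial in the length of that program. The set $Z$ and the integer $D$ do not depend on $\mathcal F$.

An efficiently computable function with a small common denominator is its own estimator. We use three further rules.

* For a sum of two functions, the bounds add. Two $\mathcal F$-estimators use the same $f$.
* For a product of two functions, the bounds multiply, by using independent seeds. At most one factor may be an $\mathcal F$-estimator.
* Summing over a variable that ranges over a small set $Y$ multiplies the bound by $|Y|$: choose the variable at random and multiply by $|Y|$.

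In particular, a product of two $X\times X$ matrices with bounds $\beta_1,\beta_2$ has bound $Q\beta_1\beta_2$. Each argument below applies these rules a bounded number of times, so seed sets and denominators stay small.

**Lemma 1 (exact reweighting).** *Let $\Omega$ be a small set, and let $\varphi:\Omega\to\mathbb Q$ have sum zero and an estimator with bound $1/(2|\Omega|)$. Then the distribution $1/|\Omega|+\varphi$ can be sampled exactly and efficiently from a uniform element of a small set. The same holds for an $\mathcal F$-estimator, given in addition a program for a uniform member of $\mathcal F$.*

*Proof.* Choose $\omega,\omega'\in\Omega$ and the seed $z$ independently and uniformly. Output $\omega$ with probability $\frac12+|\Omega|\tilde\varphi(\omega,z)$, and otherwise output $\omega'$. This coin is simulated by a uniform element of $[2D]$.

Since $\varphi$ has sum zero, the second alternative has total probability exactly $\frac12$. So a given element $\omega$ is output with probability

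$$\frac1{|\Omega|}\Big(\frac12+|\Omega|\varphi(\omega)\Big)+\frac1{2|\Omega|}=\frac1{|\Omega|}+\varphi(\omega).\qquad\square$$

## 3. Two identities in the centraliser algebra

All implied constants in this section are absolute. For $x,y\in X$, let $U_{x,y}$ be the average of $\rho(g)$ over the permutations with $gx=y$. The average of all the $U_{x,y}$ is $U$.

**Lemma 2 (inversion).** *There is an $X\times X$ matrix $W$ such that*

$$A=\sum_{x,y\in X}(AW)(y,x)\,U_{x,y}\qquad\text{for all }A\in\mathcal A. \tag{2}$$

*The matrix $Q^2W$ is integral, and $W$ has an estimator with bound $\beta_W=(k+1)^k(k+1)!$.*

*Proof.* Let $\chi_\lambda$ be the irreducible character indexed by $\lambda\vdash n$, and put

$$\kappa=\sum_{\lambda_1\ge n-k}\chi_\lambda(1)\chi_\lambda.$$

By Young's rule, every constituent of $\rho$ has $\lambda_1\ge n-k$. The formula for central idempotents therefore gives $\mathbb E_g[\kappa(g)\rho(g)]=I$. Hence

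$$\rho(b)=\mathbb E_g\big[\kappa(b^{-1}g)\rho(g)\big]\qquad(b\in S_n). \tag{3}$$

Each $\lambda$ in the sum has at most $k+1$ parts. The determinantal formula [JK] says that

$$\chi_\lambda=\sum_{w\in S_{k+1}}\operatorname{sgn}(w)\,\xi_{\mu},\qquad \mu_i=\lambda_i-i+w(i).$$

Here $\xi_\mu$ is the permutation character on ordered set partitions of $[n]$ with block sizes $\mu_1,\dots,\mu_{k+1}$. Terms with a negative $\mu_i$ are omitted.

We have $\mu_1\ge n-k$. So for $x\in X$ we may form an ordered set partition $t_\mu(x)$ by filling blocks $2,\dots,k+1$ in order with the first $n-\mu_1$ entries of $x$. The map $t_\mu$ is equivariant and surjective. Its fibres have size $Q/m_\mu$, where $m_\mu=n!/\prod_i\mu_i!$. Thus

$$\xi_\mu(g)=\frac{m_\mu}{Q}\sum_{x\in X}\mathbf 1[t_\mu(gx)=t_\mu(x)].$$

Define

$$W(y,x)=Q^{-2}\sum_{\lambda,w}\operatorname{sgn}(w)\,\chi_\lambda(1)\,m_\mu\,\mathbf 1[t_\mu(y)=t_\mu(x)].$$

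Then $\kappa(g)=Q\sum_xW(gx,x)$, and so $\kappa(b^{-1}g)=Q\sum_x(\rho(b)W)(gx,x)$. Substituting in (3) proves (2) for $A=\rho(b)$. Linearity gives the general case.

The sum defining $W$ is indexed by a subset of $\{0,\dots,k\}^k\times S_{k+1}$. Both $\chi_\lambda(1)$ and $m_\mu$ are at most $Q$, so each term, including the factor $Q^{-2}$, has absolute value at most $1$. Both numbers are efficiently computable: after cancellation, the hook formula and the multinomial formula have $O(k)$ factors. $\square$

By (1), the all-ones matrix $QU$ is an integer combination of the $\rho(g)$. We need an explicit combination. Let $Y_i=\sum_{j<i}(j\ i)$ be the Jucys–Murphy elements, and set

$$D_{n,k}=\sum_{1\le i_1<\dots<i_k\le n}\ \prod_{j=1}^k\big(Y_{i_j}+j+1-i_j\big)\in\mathbb ZS_n.$$

**Lemma 3.** $\rho(D_{n,k})=QU$.

*Proof.* On Young's seminormal basis, $Y_i$ acts by the content $c_i$, that is, column minus row, of the box containing $i$ [Mur]. Call $n-\lambda_1$ the *depth* of $\lambda\vdash n$. It suffices to prove the following for all $n,k\ge0$: on a standard tableau of depth at most $k$, the eigenvalue of $D_{n,k}$ is $(n)_k$ if the depth is zero, and is $0$ otherwise.

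This is clear if $n=0$ or $k=0$. For the induction we use

$$D_{n,k}=D_{n-1,k}+(Y_n+k+1-n)D_{n-1,k-1}.$$

Remove the box containing $n$, and let $d$ be the depth of the remaining tableau.

If $d=0$, the eigenvalue is

$$(n-1)_k+(c_n+k+1-n)(n-1)_{k-1}=(c_n+1)(n-1)_{k-1}.$$

This is $(n)_k$ if $n$ is in the first row, and $0$ if it is in the second.

If $0<d<k$, both terms vanish by induction.

If $d=k$, the first term vanishes by induction. Also $n$ must end a first row of length $n-k$. So $c_n=n-k-1$, and the second term vanishes too. $\square$

Each factor in $D_{n,k}$ is a signed sum of at most $2n$ permutations. Expanding gives

$$D_{n,k}=\sum_{i\in\mathcal I}\epsilon_id_i,\qquad \epsilon_i\in\{0,\pm1\}, \tag{4}$$

where $(d_i)_{i\in\mathcal I}$ is an explicit family and the $\epsilon_i$ are efficiently computable.

We now define the reserve. For $x\in X$, let $\sigma_x\in S_n$ send $n-k+j$ to $x_j$ for each $j$, and be increasing on $[n-k]$. Then

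$$U_{x,y}=\mathbb E_{g\in S_{n-k}}\,\rho(\sigma_yg\sigma_x^{-1}).$$

Put $k'=\min(k,n-k)$, and let $\sum_{i\in\mathcal I'}\epsilon_i'd_i'$ be the expansion (4) of $D_{n-k,k'}$. For $\omega=(x,y,i)$ in the small set $\Omega=X\times X\times\mathcal I'$, define

$$b_\omega=\sigma_yd_i'\sigma_x^{-1},\qquad \varphi_A(\omega)=\frac{\epsilon_i'}{(n-k)_{k'}}\,(AW)(y,x).$$

Lemmas 2 and 3, together with $(*)$, give

$$A=\sum_{\omega\in\Omega}\varphi_A(\omega)\,\rho(b_\omega)\qquad(A\in\mathcal A). \tag{5}$$

If the columns of $A$ sum to zero, then the coefficients in (2) sum to zero, and so do those in (5). This follows by taking column sums.

## 4. From approximate to exact

**Proposition 4.** *There is an absolute integer constant $c_0$ with the following property. Let $n\ge2k$, and let $\rho',U'$ denote $\rho,U$ for $k$-tuples in $[n-k]$. Let $\mathcal F$ be a family in $S_{n-k}$, and let $\Theta$ be an explicit family in $S_{n-k}$. Suppose that*

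$$\rho'(\mathcal F)\rho'(\Theta)-U'$$

*has an $\mathcal F$-estimator with bound $n^{-c_0k}$.*

*Then there is a $k$-wise uniform family in $S_n$ indexed by $\mathcal F\times Z$, where $Z$ is a small set. From $z\in Z$ and a program of size $s$ for $f\in\mathcal F$, one can compute in polynomial time a program of size $s+\operatorname{poly}(k\log n)$ for the member indexed by $(f,z)$.*

The constant $c_0$ does not depend on the exponents implicit in the size of $\Theta$ or in the given estimator. The size of $Z$ does depend on them.

*Proof.* Let $B=\mathbb E_{\omega\in\Omega}\,\rho(b_\omega)$. The matrix $B-U$ has the estimator $\rho(b_\omega)-U$, with bound $1$. Set

$$\delta=\frac1{2Q^3\beta_W},\qquad p(x,y)=\frac1{Q^2}-\delta\,\big((B-U)W\big)(y,x).$$

The second term of $p$ has sum zero and an estimator with bound $1/(2Q^2)$. By Lemma 1, $p$ is a probability distribution on $X\times X$ that we can sample exactly. It has an estimator with bound $2/Q^2$. By (2),

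$$\sum_{x,y}p(x,y)U_{x,y}=U-\delta(B-U). \tag{6}$$

*The bulk.* Choose $(x,y)$ from $p$. Independently choose uniform $f\in\mathcal F$ and $\theta\in\Theta$, and output $\sigma_yf\theta\sigma_x^{-1}$. Put $\widetilde U_{x,y}=\mathbb E_{f,\theta}\,\rho(\sigma_yf\theta\sigma_x^{-1})$. By (6), the mean of $\rho$ under this distribution is

$$U-\delta(B-U)+E,\qquad\text{where } E=\sum_{x,y}p(x,y)\big(\widetilde U_{x,y}-U_{x,y}\big). \tag{7}$$

The matrix $E$ lies in $\mathcal A$ and has zero column sums.

Consider an entry of $\widetilde U_{x,y}-U_{x,y}$. If it is incompatible with $x\mapsto y$, it is zero. Otherwise it is the difference between the probabilities that $f\theta$ and a uniform element of $S_{n-k}$ take prescribed values at $k$ or fewer points. Extend these points to a $k$-tuple in $[n-k]$. This expresses the entry as a sum of entries in one column of $\rho'(\mathcal F)\rho'(\Theta)-U'$.

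So these entries have an $\mathcal F$-estimator with bound $n^{k-c_0k}$. Therefore $E$ has one with bound $2n^{k-c_0k}$, and $\delta^{-1}\varphi_E$ has one with bound

$$4Q^4\beta_W^2\,n^{k-c_0k}.$$

Choose the absolute constant $c_0$ so that this is at most $1/(2|\Omega|)$.

*The reserve.* Using one uniform member of $\mathcal F$, Lemma 1 lets us sample $\omega$ from $1/|\Omega|-\delta^{-1}\varphi_E$. Output $b_\omega$. By (5), the mean of $\rho$ is

$$B-\delta^{-1}E. \tag{8}$$

*The mixture.* Use the bulk with probability $1/(1+\delta)$ and the reserve with probability $\delta/(1+\delta)$. Since $1/\delta$ is a small integer, this choice needs only a small seed set. By (7) and (8), the mean of $\rho$ is

$$\frac{U-\delta(B-U)+E+\delta B-E}{1+\delta}=U.$$

Each branch uses a single member of $\mathcal F$, and the two branches can share it. All other choices together form a uniform element of a small set $Z$. The output is either $b_\omega$ or $\sigma_yf\theta\sigma_x^{-1}$, which gives the claim about programs. $\square$

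## 5. A shuffle whose error has a tiny estimator

Implied constants may now depend on $\varepsilon$ and $c$.

**Proposition 5.** *Fix $\varepsilon\in(0,1)$ and an integer $c\ge1$. There is an integer $m$ such that the following holds for all sufficiently large multiples $n$ of $m$ and all $1\le k\le2n^{1-\varepsilon}$. There is an explicit family $\Theta$ in $S_n$ such that, for every $\lfloor k/2\rfloor$-wise uniform family $\mathcal F$ in $S_n$, the matrix $\rho(\mathcal F)\rho(\Theta)-U$ has an $\mathcal F$-estimator with bound $n^{-ck}$. The algorithm computing the estimator does not depend on $\mathcal F$.*

The proof occupies this section. Put

$$h=\lfloor k/2\rfloor,\qquad m=2^{\lceil110/\varepsilon\rceil},\qquad R=\lceil2\log n/\log m\rceil.$$

Then $m^R\ge n^2$ and $36^R\le36\,n^{\varepsilon/10}$.

### 5.1 The shuffle

Choose $\ell$ with $m!\le2^\ell<2\,m!$. Form a list of $2^\ell$ permutations of $\{0,\dots,m-1\}$ out of whole cosets of the group of cyclic shifts, using every coset once or twice. This is possible because $m$ divides $2^\ell$.

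A *switch* reads $\ell$ bits and uses them to select a permutation from this list. With uniform bits it has two properties.

1. The image of any one point is uniform.
2. Any $j\ge1$ distinct points go to prescribed images with probability at most $2/(m)_j\le(6/m)^j$.

The last inequality follows from $(m)_j\ge(m!)^{j/m}\ge(m/e)^j$.

Identify $[n]$ with $\{0,\dots,n-1\}$. A *round* has one switch $\pi_u$ for each $0\le u<n/m$. It is the permutation

$$u+j\,\frac nm\ \longmapsto\ mu+\pi_u(j)\qquad(0\le j<m).$$

A *pass* consists of $R$ rounds, each with its own switches. Let $T$ be the mean of $\rho$ over one pass with independent uniform bits.

A *path* is a possible trajectory $(z_0,\dots,z_R)$ of one point. Thus $z_r\equiv mz_{r-1}+a_r\pmod n$ with digits $0\le a_r<m$. A path is determined by $z_0$ and the number $a=\sum_r a_rm^{R-r}\in[0,m^R)$, and

$$z_R\equiv m^Rz_0+a\pmod n.$$

Call the path *good* if $a<n\lfloor m^R/n\rfloor$, and *bad* otherwise. We need four counts.

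* There are $nm^R$ paths.
* At most $n^2$ paths are bad.
* Any two points are joined by at most $\lceil m^R/n\rceil$ paths, of which exactly $\lfloor m^R/n\rfloor$ are good.
* Exactly $m^{R+1}$ paths pass through a given switch in a given round.

The first three follow from the congruence. For the last, a switch has $m$ inputs, and every position has $m$ possible predecessors and $m$ possible successors. These descriptions also give efficient numberings of the paths concerned.

Two paths *meet* if they use the same switch in the same round.

### 5.2 Removing the part of low degree

Let $\gamma=(\gamma_1,\dots,\gamma_k)$ be a tuple of paths with distinct starting points. For $I,J\subseteq[k]$ put

$$w(I,\gamma)=m^{R|I|}\,\Pr[\text{the pass follows }\gamma_i\text{ for all }i\in I]\ \prod_{i\notin I}\mathbf 1[\gamma_i\text{ is good}],$$

$$\hat w(J,\gamma)=\sum_{I\subseteq J}(-1)^{|J\setminus I|}\,w(I,\gamma).$$

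The probability here is zero if two of the paths in $I$ ever occupy the same position at the same time. Otherwise it is a product, over switches, of probabilities of the kind in property 2. So $w$ is efficiently computable, has denominator dividing $2^{\ell Rk}$, and satisfies

$$0\le w(I,\gamma)\le6^{Rk}. \tag{9}$$

For $x,y\in X$, write $\gamma:x\to y$ if $\gamma_i$ runs from $x_i$ to $y_i$ for each $i$. No other condition is imposed on $\gamma$. By Möbius inversion,

$$T(y,x)=m^{-Rk}\sum_{\gamma:x\to y}w([k],\gamma)=m^{-Rk}\sum_{J\subseteq[k]}\ \sum_{\gamma:x\to y}\hat w(J,\gamma). \tag{10}$$

The first expression and (9) show that $T$ has an estimator with bound

$$\beta=(2\cdot6^R/n)^k,$$

which is at most $1$ for large $n$.

Let $S$ be the part of the last expression in (10) with $|J|>h$. Let $\mathcal V\subseteq\mathbb Q^X$ be the span of the functions that depend on at most $h$ coordinates. This space is $S_n$-invariant.

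**Lemma 6.** *For every $t\ge0$, the columns of $T^{2t+1}-T(ST)^t$ lie in $\mathcal V$.*

*Proof.* For $i\notin J$, the number $\hat w(J,\gamma)$ depends on $\gamma_i$ only through the factor $\mathbf 1[\gamma_i\text{ is good}]$. Summing this factor over the paths from $x_i$ to $y_i$ gives the constant $\lfloor m^R/n\rfloor$. So for fixed $x$, the term of (10) indexed by $J$ depends only on $(y_i)_{i\in J}$. Hence the columns of $T-S$ lie in $\mathcal V$.

Let $G$ be a word of length $j$ in $S$ and $T$, and let $H\in\{S,T\}$. Then

$$T^{j+1}-HG=T(T^j-G)+(T-H)G.$$

Since $T\mathcal V\subseteq\mathcal V$, induction shows that the columns of $T^j-G$ lie in $\mathcal V$ for every such word. $\square$

### 5.3 Short descriptions of the remaining terms

Call $\gamma$ *crowded* if more than $h$ of its paths are bad or meet another path of $\gamma$.

**Lemma 7.** *If $|J|>h$ and $\hat w(J,\gamma)\ne0$, then $\gamma$ is crowded.*

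*Proof.* Otherwise some $i\in J$ has a good path $\gamma_i$ that meets no other path. By property 1, the pass follows $\gamma_i$ with probability $m^{-R}$, independently of the switches on the other paths. So $w(I\cup\{i\},\gamma)=w(I,\gamma)$ whenever $i\notin I$. The terms of $\hat w(J,\gamma)$ then cancel in pairs. $\square$

Put $q=\lceil(h+1)/2\rceil\ge k/4$. In a crowded tuple, at least $h+1$ paths are bad, meet an earlier path, or meet a later path. So in one of the two orders $1,\dots,k$ and $k,\dots,1$, at least $q$ paths are bad or meet a path that precedes them.

We encode a crowded tuple as follows, always taking the first available choice. Record such an order and a set of $q$ such indices. Then record the paths in that order.

* A path outside the chosen set is recorded in full, with $nm^R$ possibilities.
* A path in the chosen set is recorded either as a bad path, or by giving a preceding index, a round in which the two paths meet, and its number among the paths through that switch. There are at most $n^2+(k-1)Rm^{R+1}\le kRm^{R+1}$ possibilities.

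This is an efficient injection, with efficient decoding, of the crowded tuples into a small set $\mathcal C$ of size

$$|\mathcal C|=2^{k+1}(nm^R)^k\,(kRm/n)^q.$$

Its image is efficiently recognisable: decode a word, check that the result is crowded, and check that it encodes to the same word.

Let $\mathcal T$ be the set of triples $\tau=(\text{word},I,J)$ with a word in $\mathcal C$ and $I,J\subseteq[k]$. Suppose that the word is the code of a crowded $\gamma:x\to y$ with $x,y\in X$, that $I\subseteq J$, and that $|J|>h$. In that case put

$$x_\tau=x,\qquad y_\tau=y,\qquad v_\tau=(-1)^{|J\setminus I|}m^{-Rk}w(I,\gamma).$$

In all other cases put $v_\tau=0$, and let $x_\tau,y_\tau$ be a fixed tuple. By Lemma 7,

$$S(y,x)=\sum_{\tau\in\mathcal T}v_\tau\,\mathbf 1[y=y_\tau,\ x=x_\tau].$$

By (9),

$$|\mathcal T|\cdot\max_\tau|v_\tau|\le M:=2^{3k+1}n^k6^{Rk}(kRm/n)^q.$$

The $(y,x)$ entry of $T(ST)^t$ is

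$$\sum_{\tau_1,\dots,\tau_t\in\mathcal T}T(y,y_{\tau_1})\,v_{\tau_1}\,T(x_{\tau_1},y_{\tau_2})\,v_{\tau_2}\cdots v_{\tau_t}\,T(x_{\tau_t},x).$$

For constant $t$, it therefore has an estimator with bound $\beta^{t+1}M^t\le(\beta M)^t$. For large $n$ we have $kRm/n\le2Rm\,n^{-\varepsilon}\le1$, and so

$$\beta M=2^{4k+1}36^{Rk}(kRm/n)^q\le\Big(32\cdot36\,n^{\varepsilon/10}\,(2Rm\,n^{-\varepsilon})^{1/4}\Big)^k\le n^{-\varepsilon k/10}.$$

Fix $t=\lceil10(c+2)/\varepsilon\rceil$. We have proved that

$$T(ST)^t\ \text{ has an estimator with bound }\ n^{-(c+2)k}. \tag{11}$$

### 5.4 A short seed for the shuffle

Run $2t+1$ passes, each with its own bits. Following $k$ points through them reads, adaptively, at most

$$K=(2t+1)R\ell k=O(k\log n)$$

bits. We replace the uniform bits by a standard small-bias string [NN, AGHP], for which each bias can be computed exactly.

Label all bit positions by distinct elements of $\mathbb F_{2^r}$, with $r=O(\log n)$. For a label $v$, write $(1,v,\dots,v^{K-1})$ as $rK$ bits, using a basis over $\mathbb F_2$. Let $P_v\in\mathbb F_2[z]$ be the polynomial of degree less than $rK$ with these coefficients. By the Vandermonde determinant, $P_Y=\sum_{v\in Y}P_v$ is nonzero whenever $1\le|Y|\le K$.

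Choose $b=O(k\log n)$ with $2^b\ge2^KrK\,n^{(c+2)k}$. For a key $(\alpha,\alpha')\in\mathbb F_{2^b}^2$, let the bit labelled $v$ be $\operatorname{Tr}(\alpha'P_v(\alpha))$. Let $\Theta$ be the resulting family of permutations. The fields can be constructed deterministically in polynomial time [Sho], so $\Theta$ is explicit.

For $1\le|Y|\le K$, averaging over $\alpha'$ gives

$$\operatorname{bias}(Y):=\mathbb E\,(-1)^{\sum_{v\in Y}\text{bit}(v)}=\Pr_\alpha[P_Y(\alpha)=0]=2^{-b}\deg\gcd\big(P_Y,\ z^{2^b}-z\big).$$

This is at most $rK2^{-b}$. It is efficiently computable by repeated squaring modulo $P_Y$.

Fix $x\in X$. For $u\in\{0,1\}^K$, follow $x$ through the shuffle, taking $u_i$ as the value of the $i$th new bit that is read. Let $v_1,\dots,v_{j(u)}$ be the labels read, and let $y(u)$ be the final tuple. Under a random key, this run has probability

$$2^{-j(u)}\sum_{I\subseteq[j(u)]}(-1)^{\sum_{i\in I}u_i}\operatorname{bias}(\{v_i:i\in I\}),$$

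where $\operatorname{bias}(\emptyset)=1$. Each run arises from $2^{K-j(u)}$ strings $u$. The term $I=\emptyset$ is its probability under uniform bits. Hence

$$\big(\rho(\Theta)-T^{2t+1}\big)(y,x)=\mathbb E_u\ \mathbf 1[y(u)=y]\sum_{\emptyset\ne I\subseteq[j(u)]}(-1)^{\sum_{i\in I}u_i}\operatorname{bias}(\{v_i:i\in I\}).$$

The inner sum has fewer than $2^K$ terms. By the choice of $b$,

$$\rho(\Theta)-T^{2t+1}\ \text{ has an estimator with bound }\ n^{-(c+2)k}. \tag{12}$$

### 5.5 End of the proof of Proposition 5

Since $\mathcal F$ is $h$-wise uniform, $\rho(\mathcal F)-U$ annihilates $\mathcal V$. Also $U\rho(\Theta)=U$. By Lemma 6,

$$\rho(\mathcal F)\rho(\Theta)-U=\big(\rho(\mathcal F)-U\big)\Big(T(ST)^t+\big(\rho(\Theta)-T^{2t+1}\big)\Big).$$

The first factor has the $\mathcal F$-estimator $\rho(f)-U$, with bound $1$. By (11) and (12), the product has an $\mathcal F$-estimator with bound $2Qn^{-(c+2)k}\le n^{-ck}$. $\square$

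## 6. Proof of Theorem A

If $n$ is bounded in terms of $\varepsilon$, use all of $S_n$. So assume that $n$ is large, and take $c=2c_0$ in Proposition 5.

### The recursion

Put $k_0=k$ and $n_0=n$. While $k_i>0$, let $k_{i+1}=\lfloor k_i/2\rfloor$, and let $n_{i+1}$ be the largest multiple of $m$ not exceeding $n_i-k_i$. Then

$$n_i\ge n-2k-m(1+\log_2k)\ge n/2.$$

In particular $k_i\le2n_{i+1}^{1-\varepsilon}$ and $k_i\le n_{i+1}$.

We construct a $k_i$-wise uniform family $\mathcal F_i$ on $n_i$ points by descending induction. When $k_i=0$, take the identity alone.

Given $\mathcal F_{i+1}$, apply Proposition 5 with parameters $(n_{i+1},k_i)$. It gives an estimator with bound

$$n_{i+1}^{-2c_0k_i}\le(n_{i+1}+k_i)^{-c_0k_i}.$$

Proposition 4 then gives a $k_i$-wise uniform family on $n_{i+1}+k_i$ points.

Fewer than $m$ points remain to be added. To pass from $\nu-1$ points to $\nu$, replace each member $g$ by the $\nu$ permutations $(j\ \nu)g$, for $j\in[\nu]$. The elements $(j\ \nu)$, with $(\nu\ \nu)$ the identity, represent the cosets of $S_{\nu-1}$. So this step preserves uniformity, by $(*)$. The result is $\mathcal F_i$.

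We have $|\mathcal F_i|\le n^{O(k_i)}|\mathcal F_{i+1}|$, with a constant independent of $i$. Since $\sum_i k_i\le2k$, it follows that $|\mathcal F_0|\le n^{O(k)}$.

To decode an index, we compute one program at each of the $O(\log k)$ stages. Program size grows only additively, by $\operatorname{poly}(k\log n)$ at each stage. So $\mathcal F_0$ is explicit.

### Making the permutations distinct

Write $\mathcal F_0=(g_s)_{s\in[N_0]}$. Put $r=\lceil\log_2n\rceil$ and $L=\lceil\log_2N_0\rceil+kr$. Since $L=O(k\log n)$, we have $2L\le n$.

Let $H\cong\mathbb F_2^L$ be the group generated by the transpositions $(2i-1\ \ 2i)$ for $i\le L$. Fix distinct $a_1,\dots,a_L\in\mathbb F_{2^r}$, and put

$$H_0=\big\{(\operatorname{Tr}P(a_i))_{i\le L}\ :\ P\in\mathbb F_{2^r}[z],\ \deg P<k\big\}\le H.$$

Any $k$ coordinates are uniform on $H_0$, and hence on each of its cosets. A $k$-tuple of points meets at most $k$ of the $L$ pairs. So the average of $\rho$ over any coset of $H_0$ equals $\rho(H)$.

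Since $\dim H_0\le kr$, there are at least $N_0$ cosets. By linear algebra we can efficiently assign distinct cosets $C_s$ to the indices $s\in[N_0]$.

Let $\bar g_s$ be the unique element of $g_sH$ with $\bar g_s(2i-1)<\bar g_s(2i)$ for all $i\le L$. It is found with $2L$ evaluations of $g_s$. Our final family is

$$\big(\bar g_s\eta\ :\ s\in[N_0],\ \eta\in C_s\big).$$

It is explicit. The average of $\rho$ over it is

$$\mathbb E_s\,\rho(\bar g_s)\rho(H)=\mathbb E_s\,\rho(g_s)\rho(H)=U.$$

The permutation $\bar g_s\eta$ reverses the order of the $i$th pair exactly when $\eta_i=1$. So it determines $\eta$, and then $s$. Thus the members are distinct. $\square$

## 7. Proof of Theorem B

### A family of small size for every $k$

If $k>n/2$, use $S_n$, which has at most $n^{2k}$ elements. So suppose $n\ge2k$. In this step, let "efficient" mean in time $n^{O(k)}$. The proofs of Lemma 1 and Proposition 4 hold unchanged with this meaning.

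We choose $\theta_1,\theta_2,\ldots\in S_{n-k}$ greedily. Put $G_j=\sum_{i\le j}(\rho'(\theta_i)-U')$. For uniform $\theta$, the Frobenius inner product $\langle G_j,\rho'(\theta)-U'\rangle$ has mean zero. Fixing the values of $\theta$ one at a time by the method of conditional expectations, we find in time $n^{O(k)}$ a permutation $\theta_{j+1}$ for which this inner product is at most zero. Then

$$\|G_{j+1}\|^2\le\|G_j\|^2+Q.$$

Stop at $j=Qn^{2c_0k}$, and let $\Theta=(\theta_i)_{i\le j}$. Every entry of $\rho'(\Theta)-U'=G_j/j$ has absolute value at most $n^{-c_0k}$. We have computed this matrix exactly, so it is its own estimator.

Apply Proposition 4 with $\mathcal F$ consisting of the identity alone. This lists a $k$-wise uniform family of size $n^{O(k)}$ in time $n^{O(k)}$, with absolute constants.

### Every admissible size

Let $\mathcal G$ be the family just constructed, or the one from Theorem A, and let $N_0$ be its size. Every left translate of $\mathcal G$ is $k$-wise uniform, and we may choose a translate with any prescribed first member.

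In (4) we have $\sum_i\epsilon_i=Q$, by Lemma 3. Therefore

$$D_{n,k}=Q\cdot1+\sum_{i\in\mathcal I}\epsilon_i(d_i-1).$$

Let $N\ge N_0^2|\mathcal I|$ be a multiple of $Q$. Write $N=aN_0+bQ$ with $0\le b<N_0/Q$. Then $a\ge b|\mathcal I|$. Take $a$ translates of $\mathcal G$, and assign a separate one to each pair $(j,i)\in[b]\times\mathcal I$.

* If $\epsilon_i=1$, choose the translate to begin with the identity, and replace that member by $d_i$.
* If $\epsilon_i=-1$, choose it to begin with $d_i$, and replace that member by the identity.

Let all other translates be $\mathcal G$ itself. Finally, append $bQ$ copies of the identity.

The resulting family has $N$ members, and the sum of their matrices is

$$aN_0U+b\,\rho(D_{n,k})=NU.$$

The member with a given index is located by integer division. This gives both running-time claims. $\square$

## 8. Proof of Theorem C

Restriction to $X$ is injective on the real span of the $P(g)^{\otimes k}$, because statistics of $k$-tuples determine those of shorter tuples. So we may identify $P(g)^{\otimes k}$ with $\rho(g)$, and $\mathbf J$ with $QU$. By (1), $\Lambda$ is then the lattice generated by the $\rho(g)$. Its rank is at most $Q^2$.

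We first make (1) quantitative.

**Claim.** *There is an integer $M_0\le n^{O(k)}$ such that every $A'\in\Lambda$ with entries in $[0,Q^2]$ is a signed sum of at most $M_0$ matrices $\rho(g)$.*

Put $\Delta=Q^2(n-k)_{k'}$, with $k'$ as in Section 3. The group $\Lambda/\Delta\Lambda$ has order at most $\Delta^{Q^2}$ and is generated by the images of the $\rho(g)$. Each generator that enlarges a subgroup at least doubles it, so $Q^2\log_2\Delta$ of them suffice. Hence

$$A'=A_1+\Delta A_2,$$

where $A_1$ is a sum of at most $\Delta Q^2\log_2\Delta$ matrices $\rho(g)$, and $A_2\in\Lambda$. The entries of $A_2$ are integers of absolute value at most $n^{O(k)}$.

By Lemma 2, the coefficients $\Delta\varphi_{A_2}(\omega)$ in the expansion (5) of $\Delta A_2$ are integers of absolute value at most $n^{O(k)}$. Since $\Omega$ is small, the claim follows.

By Theorem B there is a family $\mathcal G$ whose matrices sum to $\lambda_0\mathbf J$, for an integer $\lambda_0\le n^{O(k)}$. Choose $C$ so that $n^{Ck}\ge M_0\lambda_0$.

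Let $A$ satisfy the hypothesis of the theorem. Then $A-M_0\lambda_0\mathbf J\in\mathcal K$. By Carathéodory's theorem this matrix equals $\sum_{i\le Q^2}c_i\rho(g_i)$ with all $c_i\ge0$. Thus

$$A=\sum_i\lfloor c_i\rfloor\rho(g_i)+A'+M_0\lambda_0\mathbf J,\qquad A'=\sum_i\big(c_i-\lfloor c_i\rfloor\big)\rho(g_i).$$

The first equation shows that $A'\in\Lambda$. The second shows that its entries lie in $[0,Q^2]$.

Write $A'$ as a signed sum of at most $M_0$ terms, using the claim. Write $M_0\lambda_0\mathbf J$ as the sum over $M_0$ translates of $\mathcal G$, choosing for each negative term $-\rho(g)$ a separate translate that contains $g$. All negative terms cancel, so $A$ is a sum of matrices $\rho(g)$. $\square$
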